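\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SPD}{\mathcal{P}}
\newcommand{\Uni}{\mathcal{S}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Cob}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Lie}{\mathbb{L}}
\newcommand{\gm}{\mathfrak{g}^{\mathfrak{m}}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\td}{\mathrm{d}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\sv}{\mathrm{sv}}
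\newcommand{\hooklongrightarrow}{\lhook\joinrel\longrightarrow}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[The motivic Lie algebra and averages over lattices]{Embedding the motivic Lie algebra in the cohomology of the general linear group by averaging over lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Brown, Panzer and Portner that the compactly-supported Borel classes generate a free Lie algebra, and hence a copy of the motivic Lie algebra, in the cohomology of $\GL_g(\ZZ)$ and of $\mathcal{A}_g$. We write the product of these classes as a sum over sublattices and detect it by averaging over parabolic subgroups. The tools are Stokes' theorem, the geometry of numbers, and exponential mixing on the space of lattices. The proof applies to all canonical forms of compact type, and so settles a conjecture of Brown, Chan, Galatius and Payne.
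\end{abstract}
\maketitle

\section{Introduction}

The Lie algebra $\gm$ of the category of mixed Tate motives over $\ZZ$ is free, with one generator for each of the forms
\[
 \omega^{4k+1}=\tr\big((X^{-1}\td X)^{4k+1}\big),\qquad k\geq 1,
\]
which generate the stable cohomology of $\GL_g(\ZZ)$. Here $X$ lies in the space $\SPD_g$ of positive definite symmetric $g\times g$ matrices. In rank $g=2k+1$, the form $\omega^{4k+1}$ also defines a compactly-supported class $[\omega_c^{4k+1}]$ of degree $2g$ \cite{Br23}. These classes are primitive elements of the Hopf algebra
\[
 \HH_c=\bigoplus_{g\geq 0}H_c^\bullet\big(\SPD_g/\GL_g(\ZZ);\RR\big)
\]
of \cite{AMP,BCGP}, and one may ask for the relations between them. Brown, Panzer and Portner showed that there are none. We give a new proof of their two main theorems \cite[Theorems 1 and 2]{BPP}.

\begin{thm}\label{thm:GL}
The assignment $\omega_c^{4k+1}\mapsto[\omega_c^{4k+1}]$ extends to an injective morphism of graded Lie algebras into the primitives of $\HH_c$,
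\[
 \gm\otimes\RR\;\cong\;\Lie(\omega_c^5,\omega_c^9,\ldots)\otimes\RR
 \hooklongrightarrow\bigoplus_{g>0}H_c^{2g}\big(\SPD_g/\GL_g(\ZZ);\RR\big).
\]
Here $\Lie$ denotes the free Lie algebra, and the isomorphism on the left is canonical.
\end{thm}

\begin{thm}\label{thm:Ag}
The same holds with target $\bigoplus_{g>0}W_0H_c^{2g}(\mathcal{A}_g;\RR)$, where $\mathcal{A}_g$ is the moduli space of principally polarized abelian varieties of dimension $g$.
\end{thm}

With no extra work we obtain more. For odd $g\geq3$, let $V_g$ be the ideal generated by $\omega^{2g-1}$ in the real exterior algebra on $\omega^5,\omega^9,\ldots,\omega^{2g-1}$. Put $V_g=0$ for all other $g$, and $V=\bigoplus_gV_g$. The elements $\omega\in V$ are the \emph{canonical forms of compact type}. Each defines a class $[\omega_c]\in\HH_c$ of degree one higher.

\begin{thm}\label{thm:tensor}
The map $\omega\mapsto[\omega_c]$ extends to an injection of the tensor algebra on $V[-1]$ into $\HH_c$, and into $\bigoplus_gW_0H_c^\bullet(\mathcal{A}_g;\RR)$.
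\end{thm}

This is Conjecture~1.16 of \cite{BCGP}. It answers the question at the end of \cite[\S5.3]{BPP}.

The earlier proofs of theorem~\ref{thm:GL} pass through Kontsevich's graph complex. The proof in \cite{BPP} identifies the canonical graph integrals with those of Rossi and Willwacher, relates these to the single-valued associator, and applies Brown's theorem \cite{Br12} that $\gm$ acts faithfully on the fundamental groupoid of $\mathbb{P}^1\setminus\{0,1,\infty\}$. A shorter route, also described in \cite{BPP}, combines the wheel integrals of \cite{BS} with Willwacher's extension \cite{Wil} of Brown's theorem to the Grothendieck--Teichm\"uller Lie algebra. Patzt and Willwacher \cite{PW} streamline the passage to graphs and prove an essentially equivalent result.

Our argument takes place entirely on the space of lattices. Freeness is proved without graphs, associators or multiple zeta values, and without computing any period. In particular we bypass, and do not reprove, the statement about graph cocycles \cite[Theorem 3]{BPP} from which theorems \ref{thm:GL} and \ref{thm:Ag} were first deduced.

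\subsection{Overview}
A point of $\SPD_n/\GL_n(\ZZ)$ is a Euclidean lattice $L$. On differential forms, the product in $\HH_c$ is given, up to order and sign, by a sum over sublattices:
\[
 (\alpha*\beta)(L)=\sum_{M\subset L}\alpha(M)\wedge\beta(L/M).
\]
Averaging a compactly-supported form over all lattices gives an element $\overline{\alpha}$ of the finite-dimensional space $A_n$ of invariant forms. This detects $[\omega_c]$. To detect products, we average over lattices equipped with a flag of type $(a_1,\ldots,a_r)$, and cut off the covolumes of the graded pieces using a large parameter $T$. The result is an element $J^T$ of the cobar complex of $\bigoplus_nA_n$. The proof then has three steps.
\begin{enumerate}
\item If a form is exact, then $J^T$ is a coboundary up to a small error. Indeed, Stokes' theorem produces one boundary term for each step of the flag, and by equidistribution that step can be forgotten (proposition~\ref{prop:exact}).
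\item For a product $\alpha_1*\cdots*\alpha_r$ whose factors live at very different scales, only one flag matters, and the part of $J^T$ of length $r$ tends to $\pm\overline{\alpha}_1\otimes\cdots\otimes\overline{\alpha}_r$ (proposition~\ref{prop:product}).
\item No non-zero element of $V^{\otimes r}$ is a coboundary (proposition~\ref{prop:cobar}).
\end{enumerate}

The closest antecedent of this method is Franke's topological model \cite{Fra} for the summand of Eisenstein cohomology containing the constant representation; see \cite{Den} for a recent application to $\SL_n(\ZZ)$. Our cobar complex is a level one version of his complex of compact duals. Franke's results rest on his description of cohomology by automorphic forms, which we do not use: steps (1) and (2) supply directly the one injectivity statement we need. Step (3) is a standard change of rings. It parallels the work of Kupers, Rudenko and Sierra \cite{KRS}, who obtain a cofree Lie coalgebra from the homology of general linear groups of number \emph{fields} by working modulo the stabilisation class. The product $*$ is the analogue for differential forms of the Hall product of \cite{KSV}. The cut-off is modelled on Arthur's truncation and on the Harder--Narasimhan filtration, and lemma~\ref{lem:equi} is proved by Margulis' thickening argument.

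\subsection{Summary}
In \S\ref{sec:hall} we identify the product on $\HH_c$, and in \S\ref{sec:cobar} we study the cobar complex. The main technical result, theorem~\ref{thm:main}, is proved in \S\ref{sec:main}. It says that any classes of rank at least two with linearly independent averages generate a tensor algebra. Theorems \ref{thm:GL}--\ref{thm:tensor} are deduced in \S\ref{sec:applications}.

\section{Products on the space of lattices}\label{sec:hall}

\subsection{Euclidean lattices}
A \emph{lattice} is a free abelian group $L$ of finite rank with a positive definite quadratic form $Q$ on $L\otimes\RR$. We write $\det L$ for the determinant of its Gram matrix. Sublattices $M\subset L$ are always primitive, and $L/M$ carries the form $y\mapsto\min_{z\in M\otimes\RR}Q(y+z)$.

Let $\ell^-(L)$ be the logarithm of the minimum of $Q$ on $L\setminus\{0\}$. Let $\ell^+(L)$ be the logarithm of the least $c$ such that the vectors with $Q\leq c$ span $L\otimes\QQ$. We use the following facts, in which constants depend only on the rank $n$.
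\begin{enumerate}
\item[(L1)] $\ell^-(L)\geq\min\{\ell^-(M),\ell^-(L/M)\}$ and $\ell^+(L)\leq\max\{\ell^+(M),\ell^+(L/M)\}+O(1)$.
\item[(L2)] If $M,M'\subset L$ and $\ell^+(M)<\ell^-(L/M')$, then $M\subset M'$.
\item[(L3)] $\ell^+(L)+(n-1)\ell^-(L)-O(1)\leq\log\det L\leq n\,\ell^+(L)$.
\item[(L4)] A set of lattices is relatively compact if and only if $\ell^\pm$ are bounded on it.
\item[(L5)] For $T\geq0$, a Haar-random lattice of determinant one has $\ell^-<-T$ with probability $O(e^{-T})$.
\end{enumerate}
The first two follow from the definitions; for the bound on $\ell^+$, lift short vectors of $L/M$ and reduce them modulo short vectors of $M$. Fact (L3) consists of Minkowski's second theorem and Hadamard's inequality, and (L4) is Mahler's criterion \cite{Cas}. Fact (L5) follows from Siegel's mean value formula \cite{Sie}.

\subsection{The Hall product}
Put $\Gamma_n=\GL_n(\ZZ)$. An element $h\in\GL_n(\RR)$ acts on $\SPD_n$ by $Q\mapsto h^\intercal Qh$, and we write $h^*$ for the pull-back of forms. Let $\EE_n$ be the complex of smooth $\Gamma_n$-invariant forms on $\SPD_n$ whose support is compact modulo $\Gamma_n$. It computes $H_c^\bullet(\SPD_n/\Gamma_n;\RR)$. We write $\|\xi\|$ for the $C^p$ norm with respect to the invariant metric, where $p\geq1$ is large enough for theorem~\ref{thm:mixing} below in all ranks up to $n$.

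For $\alpha_j\in\EE_{b_j}$ with $b_1+\cdots+b_s=n$, define a form on $\SPD_n$ by
\begin{equation}\label{eq:hall}
 \alpha_1*\cdots*\alpha_s=\sum_{M_\bullet}\alpha_1(M_1)\wedge\alpha_2(M_2/M_1)\wedge\cdots\wedge\alpha_s(M_s/M_{s-1}).
\end{equation}
The sum is over flags $0=M_0\subset\cdots\subset M_s=L=\ZZ^n$ with $M_j/M_{j-1}$ of rank $b_j$. The symbol $\alpha_j(M_j/M_{j-1})$ denotes the pull-back of $\alpha_j$ along the map $\SPD_n\to\SPD_{b_j}$ given by any basis of $M_j/M_{j-1}$. We say that a flag \emph{contributes} at $Q$ if each $M_j/M_{j-1}$ lies in the support of $\alpha_j$.

For such a flag the $\ell^+(M_j)$ are bounded, so the sum is locally finite. It lies in $\EE_n$ by (L1) and (L4). The product $*$ is associative and satisfies the Leibniz rule.

For $u\in\RR$, let $\alpha^u$ be the pull-back of $\alpha$ along the isometry $Q\mapsto e^{-u}Q$. If $\alpha$ is closed and $\iota$ denotes contraction with the Euler vector field, then
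\begin{equation}\label{eq:cartan}
 \partial_u\alpha^u=-\td(\iota\alpha)^u.
\end{equation}
In particular the class of $\alpha^u$ does not depend on $u$.

\begin{lem}\label{lem:scales}
Fix closed homogeneous forms $\alpha_j\in\EE_{b_j}$ and put
\[
 \eta_\lambda=\alpha_1^{\lambda}*\alpha_2^{2\lambda}*\cdots*\alpha_s^{s\lambda}.
\]
For all sufficiently large $\lambda$ the following hold.
\begin{enumerate}
\item[(i)] If $M_\bullet$ contributes to $\eta_\lambda$ at $Q$, then $\ell^\pm(L)=O(\lambda)$ and, for $0<j<s$,
\[
 \ell^+(M_j)\leq j\lambda+O(1),\qquad\ell^-(L/M_j)\geq(j+1)\lambda-O(1).
\]
\item[(ii)] The form $\eta_\lambda$, and each term of the sum defining it, has norm $O(1)$.
\item[(iii)] We have $\partial_\lambda\eta_\lambda=\td\theta_\lambda$ for a smooth family $\theta_\lambda\in\EE_n$ with $\|\theta_\lambda\|=O(1)$ and with $\ell^\pm=O(\lambda)$ on its support.
\end{enumerate}
\end{lem}

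\begin{proof}
Since $\ell^\pm(M_j/M_{j-1})=j\lambda+O(1)$, part (i) follows from (L1). By (i) and (L2), at most one flag contributes at each point.

The map $\SPD_n\to\prod_j\SPD_{b_j}$ attached to a flag is equivariant for the real parabolic subgroup fixing that flag, which acts transitively and by isometries on both sides. Its derivatives are therefore bounded, uniformly in the flag. This gives (ii).

By \eqref{eq:cartan} we may take $\theta_\lambda$ to be a fixed linear combination of the products obtained from $\eta_\lambda$ by replacing one $\alpha_j$ with $\iota\alpha_j$. The proofs of (i) and (ii) apply to each of them.
\end{proof}

\subsection{Comparison with the Hopf algebra}
The Hopf algebra structures of \cite{AMP} and \cite{BCGP} coincide \cite{PP}. We recall the first. The sharbly complex is spanned by antisymmetric symbols $[v]=[v_1,\ldots,v_N]$, taken modulo $\Gamma_n$, where the $v_i$ are non-zero integral linear forms on $L=\ZZ^n$ which span the dual of $L\otimes\QQ$. Its homology is dual to $H_c^\bullet(\SPD_n/\Gamma_n)$ under the pairing \cite[\S4]{AMP}
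\[
 \langle\alpha,[v]\rangle=\int_{\RR_{>0}^N}q_v^*\alpha,\qquad q_v(c)=\sum_ic_iv_i^2.
\]
The product on $\HH_c$ is dual to the coproduct
\begin{equation}\label{eq:coproduct}
 [v]\longmapsto\sum_M\operatorname{sgn}(S)\,[v_S]\otimes[\bar v].
\end{equation}
Here $M\subset L$ runs over the intersections of kernels of some of the $v_i$, and $S=\{i:v_i|_M=0\}$. The tuple $v_S=(v_i)_{i\in S}$ consists of forms on $L/M$, the tuple $\bar v=(v_i|_M)_{i\notin S}$ consists of forms on $M$, and $\operatorname{sgn}(S)$ is the sign of the shuffle.

\begin{lem}\label{lem:comparison}
For closed homogeneous $\alpha\in\EE_a$ and $\beta\in\EE_b$ we have $[\alpha*\beta]=\pm[\beta]\cdot[\alpha]$ in $\HH_c$.
\end{lem}

\begin{proof}
We start with a compactness statement. Let $\rho_k$ be semi-definite forms tending to zero, and let $c^{(k)}\in\RR_{\geq0}^N$.
\begin{itemize}
\item[($\dagger$)] If $q_v(c^{(k)})+\rho_k$ stays in a compact subset of $\SPD_n/\Gamma_n$, then a subsequence of $c^{(k)}$ converges to a point $c$ with $q_v(c)$ definite.
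\end{itemize}
Indeed, $\ell^+$ is bounded, so each $v_i$ takes a non-zero integer value on a vector of bounded length. This bounds $c_i^{(k)}$. The kernel of a limit $q_v(c)$ is a rational subspace, and it is zero because $\ell^-$ is bounded below.

Now fix $[v]$ and consider $\langle\alpha^{\log\epsilon}*\beta,[v]\rangle$ as $\epsilon\to0$. Suppose that $M$ contributes at $Q=q_v(c)$. Then $M\otimes\QQ$ is spanned by vectors of $M$ with $Q\leq C\epsilon$, and $Q\geq1/C$ on $L\setminus M$, where $C$ depends only on $\alpha$ and $\beta$. Let $M'$ be the common kernel of those $v_i$ with $c_i>C\epsilon$. Since the $v_i$ take integer values, $M\subset M'$. There are finitely many possibilities for $M'$, and on a fixed basis of each we have $Q=O(\epsilon)$. So $M'\subset M$ for small $\epsilon$. Thus only the finitely many $M$ in \eqref{eq:coproduct} contribute.

For such an $M$, substitute $c_i=\epsilon c_i'$ for $i\notin S$. The integrand becomes
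\[
 \alpha\big(q_{\bar v}(c')\big)\wedge\beta\big(q_{v_S}(c_S)+\epsilon\rho(c')\big),
\]
where $\rho(c')$ is the semi-definite form induced on $L/M$ by $\sum_{i\notin S}c_i'v_i^2$. It is smooth wherever $q_{\bar v}(c')$ is definite. Apply ($\dagger$) first to $\bar v$ and then to $v_S$. It shows that, for small $\epsilon$, the integrand is supported in a fixed compact set on which $q_{\bar v}$ and $q_{v_S}$ are both definite. Hence the integral tends to
\[
 (-1)^{\deg\alpha\deg\beta}\operatorname{sgn}(S)\,\langle\beta,[v_S]\rangle\,\langle\alpha,[\bar v]\rangle.
\]
On a sharbly cycle the pairing with $\alpha^{\log\epsilon}*\beta$ is independent of $\epsilon$, and the lemma follows.
\end{proof}

\section{Invariant forms and their cobar complex}\label{sec:cobar}

Write $\SPD_n=\RR\times\Uni_n$ by setting $Q=e^xQ'$ with $\det Q'=1$. Let $A_n$ be the space of forms on $\Uni_n$ invariant under $\SL_n^\pm(\RR)=\{h:\det h=\pm1\}$. We also view them as forms on $\SPD_n$. It is classical that
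\[
 A_n=\bigwedge\big(\omega^{4k+1}:3\leq2k+1\leq n\big),
\]
that these forms are closed, and that $\omega^{4k+1}$ vanishes on $\SPD_n$ if $2k+1>n$; see \cite{Bor,Br23}. Put $A_0=\RR$. Restriction to block-diagonal matrices defines coassociative algebra maps
\[
 \Delta_{a,b}\colon A_{a+b}\longrightarrow A_a\otimes A_b,\qquad
 \omega^{4k+1}\longmapsto\omega^{4k+1}\otimes1+1\otimes\omega^{4k+1}.
\]
Both $\Delta_{1,n-1}$ and $\Delta_{n-1,1}$ are the natural surjection $A_n\to A_{n-1}$, whose kernel is $V_n$. Moreover $\Delta_{a,b}(V_{a+b})=0$ whenever $a,b\geq1$.

For a composition $\ba=(a_1,\ldots,a_r)$ of $n$ into positive parts, put $A_\ba=A_{a_1}\otimes\cdots\otimes A_{a_r}$. Let $\ba(i)$ be obtained from $\ba$ by merging $a_i$ and $a_{i+1}$. Let $\Delta_i\colon A_{\ba(i)}\to A_\ba$ be $\Delta_{a_i,a_{i+1}}$ applied to the $i$th factor. The \emph{cobar complex} is the finite-dimensional complex
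\[
 \Cob_n^r=\bigoplus_{\ba\text{ of length }r}A_\ba,\qquad
 (\delta y)_\ba=\sum_{i=1}^{r-1}(-1)^{i-1}\Delta_i\,y_{\ba(i)}.
\]
We set $\Cob^r=\bigoplus_{n\geq1}\Cob_n^r$. It contains $V^{\otimes r}$.

\begin{prop}\label{prop:cobar}
For every $r\geq1$ we have $V^{\otimes r}\cap\delta(\Cob^{r-1})=0$.
\end{prop}

\begin{proof}
The transposes of the $\Delta_{a,b}$ make $R=\bigoplus_{n\geq0}A_n^\vee$ an associative algebra. We grade it by $n$ only, and write $R_+$ for the part with $n>0$. The graded dual of $\Cob^\bullet$ is the bar complex $R_+^{\otimes\bullet}$, in positive lengths.

Let $t\in A_1^\vee$ be dual to $1$. Left and right multiplication by $t$ are both transpose to the surjections $A_n\to A_{n-1}$. So $t$ is central, it is not a zero divisor, and
\[
 \bar R=R/tR=\RR\oplus V^\vee.
\]
All products in $\bar R_+=V^\vee$ vanish, because $\Delta_{a,b}$ kills $V$. It suffices to show that every element of $\bar R_+^{\otimes r}$ lifts to a cycle in $R_+^{\otimes r}$, since cycles annihilate coboundaries.

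Evaluation at $1\in A_n$ defines an algebra map $R\to\RR[t]$. Let $B_r=R\otimes R_+^{\otimes r}\otimes\RR[t]$ be the bar resolution of the left $R$-module $\RR[t]$. Multiplication by $t$ is injective on each $B_r$ and on $\RR[t]$. Hence $B/tB$ is a free resolution of the $\bar R$-module $\RR[t]/(t)=\RR$. It maps naturally to the bar resolution $\bar R\otimes\bar R_+^{\otimes\bullet}$ of the same module, and this map between free resolutions is a homotopy equivalence. Applying $\RR\otimes_{\bar R}-$, we find that the composite of chain maps
\[
 R_+^{\otimes\bullet}\otimes\RR[t]\xrightarrow{\ t\mapsto0\ }R_+^{\otimes\bullet}\longrightarrow\bar R_+^{\otimes\bullet}
\]
is a quasi-isomorphism. The last complex has zero differential, so each of its elements is the image of a cycle in the middle complex.
\end{proof}

\section{Classes with independent averages generate a tensor algebra}\label{sec:main}

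\subsection{Truncated constant terms}
Let $\ba=(a_1,\ldots,a_r)$ be a composition of $n$. Let $H_\ba\subset\GL_n(\RR)$ be the group of block upper triangular matrices whose diagonal blocks have sizes $a_i$ and determinants $\pm1$. The space $Y_\ba=H_\ba/(H_\ba\cap\Gamma_n)$ has an $H_\ba$-invariant probability measure. It projects to the product of the Haar probability measures on the spaces $Y_{(a_i)}$ of lattices of determinant one. For $\xi\in\EE_n$ put
\[
 \xi_\ba=\int_{Y_\ba}h^*\xi\;\td h.
\]
All derivatives of $\xi$ are bounded, so this operation commutes with $\td$.

The block-diagonal matrices form a subspace
\[
 \SPD_\ba=\prod_i\SPD_{a_i}=\RR^r\times\prod_i\Uni_{a_i}
\]
of $\SPD_n$. The restriction of $\xi_\ba$ to it is invariant under $\prod_i\SL^\pm_{a_i}(\RR)$. It is therefore an element
\[
 \CT_\ba\,\xi\in\Omega^\bullet(\RR^r)\otimes A_\ba,
\]
and $\td$ acts only on the first factor. Its coefficients at $x\in\RR^r$ are determined by the value of $\xi_\ba$ at
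\[
 Q_x=\diag(e^{x_1}I_{a_1},\ldots,e^{x_r}I_{a_r}).
\]
This value involves $\xi$ only at the lattices $(\ZZ^n,h^\intercal Q_xh)$ with $h\in H_\ba$. Let $0=Z_0\subset\cdots\subset Z_r=\ZZ^n$ be the standard flag of type $\ba$. In such a lattice, $Z_i/Z_{i-1}$ has Gram matrix $e^{x_i}h_i^\intercal h_i$, where $h_i$ is the $i$th diagonal block of $h$.

\begin{defn}
For $T\geq1$ put
\[
 D_\ba^T=\big\{x\in\RR^r:\ x_i-x_{i+1}\leq(a_i+a_{i+1})T\ \text{ for }1\leq i<r\big\},
\]
and
\[
 J_\ba^T(\xi)=\int_{D_\ba^T}\CT_\ba\,\xi\ \in A_\ba.
\]
Only the component involving $\td x_1\wedge\cdots\wedge\td x_r$ contributes to the integral. The $J_\ba^T(\xi)$ with $\ba$ of length $r$ form an element $J_r^T(\xi)\in\Cob_n^r$. The element $\overline{\xi}=J_1^T(\xi)\in A_n$ does not depend on $T$. We call it the \emph{average} of $\xi$.
\end{defn}

The integrand has compact support in $D_\ba^T$, by the next lemma. In particular the average of an exact form is zero.

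\begin{lem}\label{lem:support}
Let $x\in D_\ba^T$ and $h\in H_\ba$. If $L=(\ZZ^n,h^\intercal Q_xh)$ satisfies $|\ell^\pm(L)|\leq K$, then $|x|=O(K+T)$.
\end{lem}

\begin{proof}
By (L3) applied to $Z_1$ we have $x_1\geq-K-O(1)$. The inequalities defining $D_\ba^T$ then give $x_i\geq-K-O(T)$ for all $i$. The upper bound follows from $\sum_ia_ix_i=\log\det L\leq nK$.
\end{proof}

\subsection{Equidistribution}
Let $m=a+b$ with $a,b\geq1$. Put $Y=Y_{(m)}=\SL_m(\RR)/\SL_m(\ZZ)$ and
\[
 g_T=\diag(e^{bT/2}I_a,\,e^{-aT/2}I_b).
\]
Derivatives of functions on $Y$ are taken along the left action of $\SL_m(\RR)$. We use the following classical consequence of the spectral gap on $L^2(Y)$. It is stated in \cite[Theorem 2.1]{KM} with $L^2$ Sobolev norms, which are dominated by the norms used here.

\begin{thm}[Exponential mixing]\label{thm:mixing}
There are $\gamma>0$ and $p\geq1$ such that, for all smooth $f,\varphi$ on $Y$ with bounded derivatives of every order and all $T\geq0$,
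\[
 \int_Yf(g_Ty)\varphi(y)\,\td y=\int_Yf\int_Y\varphi+O\big(e^{-\gamma T}\|f\|_{C^p}\|\varphi\|_{C^p}\big).
\]
\end{thm}

\begin{lem}\label{lem:equi}
There is $\gamma'>0$ such that, for all such $f$,
\[
 \int_{Y_{(a,b)}}f(g_Th)\,\td h=\int_Yf+O\big(e^{-\gamma'T}\|f\|_{C^p}\big).
\]
\end{lem}

\begin{proof}
Assume $\|f\|_{C^p}=1$ and let $\epsilon>0$ be small. Let $\nu$ be the image in $Y$ of the measure on $Y_{(a,b)}$. Choose a smooth probability density $\psi$ on $\SL_m(\RR)$, supported in the $\epsilon$-ball about $1$, with $\|\psi\|_{C^p}\leq\epsilon^{-O(1)}$.

Every $g$ in this ball factors as $g=g'h$, where $h\in H_{(a,b)}$ and $g'$ is block lower triangular and within $O(\epsilon)$ of $1$. Now $h$ preserves $\nu$, and $g_Tg'g_T^{-1}$ is again within $O(\epsilon)$ of $1$. So replacing $\nu$ by the convolution $\psi\star\nu$ changes $\int f(g_Ty)\,\td\nu(y)$ by $O(\epsilon)$.

Let $\nu'$ be the restriction of $\nu$ to the lattices with $\ell^-\geq\log\epsilon$. By (L1) and (L5) it has mass $1-O(\epsilon)$, so replacing $\psi\star\nu$ by $\psi\star\nu'$ costs another $O(\epsilon)$. The measure $\psi\star\nu'$ has the smooth, compactly-supported density
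\[
 \varphi(y)=\int\sum_{g\,:\,gz=y}\psi(g)\;\td\nu'(z).
\]
The sum has at most $\epsilon^{-O(1)}$ non-zero terms. Indeed, by (L3) the lattice $z$ has $m$ independent vectors of length at most $\epsilon^{-O(1)}$, and $g$ is determined by their images in $y$. Since $\ell^-(y)\geq\log\epsilon-O(1)$, there are at most $\epsilon^{-O(1)}$ possible images.

Hence $\|\varphi\|_{C^p}\leq\epsilon^{-N}$ for a constant $N$. By theorem~\ref{thm:mixing} the total error is $O(\epsilon+\epsilon^{-N}e^{-\gamma T})$. Take $\epsilon=e^{-\gamma T/(N+1)}$.
\end{proof}

\subsection{Exact forms}
Call a family $\xi_T\in\EE_n$, defined for large $T$, \emph{tame} if $\|\xi_T\|=O(T^2)$ and $\ell^\pm=O(T^2)$ on the support of $\xi_T$.

\begin{prop}\label{prop:exact}
If $\xi_T$ is tame, then $J_r^T(\td\xi_T)-\delta J_{r-1}^T(\xi_T)\to0$ as $T\to\infty$, for every $r\geq2$.
\end{prop}

\begin{proof}
Write $\xi=\xi_T$ and fix $\ba$ of length $r$. By Stokes' theorem, $J_\ba^T(\td\xi)$ is the sum of the integrals of $\CT_\ba\,\xi$ over the $r-1$ facets of $D_\ba^T$.

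Fix $i$ and put $a=a_i$, $b=a_{i+1}$, $m=a+b$. Let $\pi\colon\RR^r\to\RR^{r-1}$ replace the pair $x_i,x_{i+1}$ by $x'=(ax_i+bx_{i+1})/m$. On the $i$th facet we have
\begin{equation}\label{eq:facet}
 x_i=x'+bT,\qquad x_{i+1}=x'-aT.
\end{equation}
Substituting this in the remaining inequalities shows that $\pi$ maps the facet isomorphically onto $D_{\ba(i)}^T$. It multiplies the boundary orientation by $(-1)^{i-1}$.

The restriction of $\xi_{\ba(i)}$ to $\SPD_\ba$ is $(\pi^*\otimes\Delta_i)\CT_{\ba(i)}\,\xi$. Its integral over the facet is therefore $(-1)^{i-1}\Delta_iJ_{\ba(i)}^T(\xi)$. By lemma~\ref{lem:support}, both this form and $\CT_\ba\,\xi$ are supported in the part of the facet where $|x|=O(T^2)$, which has polynomial volume in $T$. So it suffices to prove that, uniformly for $x$ on the facet,
\begin{equation}\label{eq:forget}
 \big|\xi_\ba-\xi_{\ba(i)}\big|_{Q_x}=O\big(e^{-\gamma'T}\|\xi\|\big).
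\end{equation}

Let $\tilde\xi(g)$ be the value of $g^*\xi$ at the identity matrix. This is a vector-valued function on $\GL_n(\RR)/\Gamma_n$ with $C^p$ norm $O(\|\xi\|)$. Embed $G=\SL_m^\pm(\RR)$ as the merged diagonal block. Let $W\subset H_{\ba(i)}$ be the normal subgroup on which that block is the identity. Then
\[
 H_{\ba(i)}=G\ltimes W,\qquad H_\ba=H_{(a,b)}\ltimes W,
\]
and likewise for integer points. By \eqref{eq:facet} we have $Q_x^{1/2}=g_Tz$, where $g_T\in G$ is as above and $z$ is a diagonal matrix commuting with $G$. Define
\[
 f(y)=\int_{W/(W\cap\Gamma_n)}\tilde\xi(yzw)\,\td w,\qquad y\in G.
\]
Conjugation by $\Gamma_m$ preserves the measure $\td w$, so $f$ is a function on $Y=G/\Gamma_m$. Since $y$ acts on the left, $\|f\|_{C^p}=O(\|\xi\|)$ independently of $z$. Transported to the identity matrix by the isometry $Q_x^{1/2}$, the values of $\xi_\ba$ and $\xi_{\ba(i)}$ at $Q_x$ are respectively
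\[
 \int_{Y_{(a,b)}}f(g_Th)\,\td h\qquad\text{and}\qquad\int_Yf(g_Ty)\,\td y=\int_Yf.
\]
So \eqref{eq:forget} follows from lemma~\ref{lem:equi}.
\end{proof}

\subsection{Products}
\begin{prop}\label{prop:product}
Let $\eta_\lambda$ be as in lemma~\ref{lem:scales}, put $\bb=(b_1,\ldots,b_s)$, and let $\ba$ be a composition of $n$ of length $r\leq s$. Then
\[
 \lim_{T\to\infty}J_\ba^T(\eta_{T^2})=
 \begin{cases}
 \pm\,\overline{\alpha}_1\otimes\cdots\otimes\overline{\alpha}_s&\text{if }\ba=\bb,\\
 0&\text{otherwise.}
 \end{cases}
\]
\end{prop}

\begin{proof}
Put $\lambda=T^2$, with $T$ large. Call $h\in Y_\ba$ \emph{good} if each lattice with Gram matrix $h_i^\intercal h_i$ has $\ell^-\geq-T$. By (L5), the remaining $h$ have measure $O(e^{-T})$.

Let $h$ be good, let $x\in D_\ba^T$, and let $L=(\ZZ^n,h^\intercal Q_xh)$. We claim that if a flag $M_\bullet$ contributes to $\eta_\lambda$ at $L$, then $\ba=\bb$ and $M_\bullet=Z_\bullet$.

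By (L3) we have $\ell^\pm(Z_i/Z_{i-1})=x_i+O(T)$. Also $x_k\leq x_i+O(T)$ for $k\leq i$. So (L1) gives
\[
 \ell^+(Z_i)\leq x_i+O(T),\qquad\ell^-(L/Z_i)\geq x_{i+1}-O(T).
\]
Fix $0<j<s$. Let $i$ be the largest index with $x_i\leq(j+\frac12)\lambda$, or $i=0$ if there is none. Since $\lambda/T\to\infty$, lemma~\ref{lem:scales}(i) gives
\[
 \ell^+(Z_i)<\ell^-(L/M_j)\quad\text{if }i>0,\qquad
 \ell^+(M_j)<\ell^-(L/Z_i)\quad\text{if }i<r.
\]
By (L2), $M_j=Z_i$. Thus every step of $M_\bullet$ is a step of $Z_\bullet$. As $r\leq s$, the claim follows.

Let $\eta^\circ$ be the term of \eqref{eq:hall} for $\eta_\lambda$ given by the flag $Z_\bullet$ if $\ba=\bb$, and let $\eta^\circ=0$ otherwise. It is invariant under $H_\ba\cap\Gamma_n$, so $\CT_\ba\,\eta^\circ$ is defined by the same formula as before. Consider $\eta_\lambda-\eta^\circ$ at the points $h^\intercal Q_xh$ with $x\in D_\ba^T$. It is bounded by lemma~\ref{lem:scales}(ii). It vanishes for good $h$ by the claim. It vanishes unless $|x|=O(T^2)$, by lemmas \ref{lem:scales}(i) and \ref{lem:support}. Therefore
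\[
 J_\ba^T(\eta_\lambda)=\int_{D_\ba^T}\CT_\ba\,\eta^\circ+O(T^{2r}e^{-T}).
\]
If $\ba=\bb$, then $\CT_\ba\,\eta^\circ$ is the exterior product of the forms $\CT_{(b_j)}\,\alpha_j^{j\lambda}$. It is supported where $x_j=j\lambda+O(1)$, which is inside $D_\ba^T$. Its integral is $\pm\overline{\alpha}_1\otimes\cdots\otimes\overline{\alpha}_s$.
\end{proof}

\subsection{Freeness}
\begin{thm}\label{thm:main}
Let $\alpha_i\in\EE_{n_i}$, for $i\in I$, be closed homogeneous forms with $n_i\geq2$. Suppose that their averages are linearly independent in $\bigoplus_nA_n$. Then the classes $[\alpha_i]$ freely generate an associative subalgebra of $\HH_c$.
\end{thm}

\begin{proof}
Proposition~\ref{prop:exact} for $r=2$ and the constant family $\alpha_i$ gives $\delta\overline{\alpha}_i=0$. As $n_i\geq2$, this implies $\overline{\alpha}_i\in V$.

For a word $w$ in the alphabet $I$, let $\eta_{w,\lambda}$ and $\theta_{w,\lambda}$ be the forms that lemma~\ref{lem:scales} attaches to the corresponding sequence of $\alpha_i$. By lemma~\ref{lem:comparison} and \eqref{eq:cartan}, the class of $\eta_{w,\lambda}$ is, up to sign, the product of the $[\alpha_i]$ in the reverse order. A non-trivial relation between these products would therefore give, in some rank $n>0$, an equation
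\[
 \sum_wc_w\,\eta_{w,\lambda_0}=\td\xi,\qquad\xi\in\EE_n,
\]
where $\lambda_0$ is large and the $c_w\in\RR$ are not all zero. By lemma~\ref{lem:scales}(iii), the family
\[
 \xi_T=\xi+\sum_wc_w\int_{\lambda_0}^{T^2}\theta_{w,\lambda}\,\td\lambda
\]
is tame and satisfies $\td\xi_T=\sum_wc_w\,\eta_{w,T^2}$.

Let $r$ be the least length of a word with $c_w\neq0$. By proposition~\ref{prop:product},
\[
 y=\lim_{T\to\infty}J_r^T(\td\xi_T)=\sum_{w=(i_1,\ldots,i_r)}\pm c_w\,\overline{\alpha}_{i_1}\otimes\cdots\otimes\overline{\alpha}_{i_r}.
\]
This is a non-zero element of $V^{\otimes r}$. If $r=1$, that is impossible, because exact forms have average zero. If $r\geq2$, proposition~\ref{prop:exact} shows that $y$ is a limit of coboundaries. Since $\Cob_n^r$ is finite-dimensional, $y$ is itself a coboundary. This contradicts proposition~\ref{prop:cobar}.
\end{proof}

\begin{remark}
Rank one must be excluded. The generator of $H_c^1(\SPD_1)$ has average $1\in A_1$, and $1\otimes1$ is the coboundary of $1\in A_2$. Correspondingly, this generator squares to zero in $\HH_c$.
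\end{remark}

\section{Applications}\label{sec:applications}

\subsection{Canonical classes for the general linear group}
We recall the definition of $[\omega_c]$ from \cite{Br23}. Let $g\geq3$ be odd. The forms in $A_g$ extend to the Borel--Serre compactification of $\Uni_g/\Gamma_g$, in the model constructed there, and those in $V_g$ vanish on its boundary. So $\omega\in V_g$ defines a relative class, that is, a class in $H_c^\bullet(\Uni_g/\Gamma_g;\RR)$. Let $\alpha'$ be a compactly-supported representative. Then $[\omega_c]$ is the class of
\[
 \alpha=\chi(x)\,\td x\wedge\alpha'\in\EE_g,
\]
where $\chi$ is a bump function on $\RR$ of integral one.

\begin{lem}\label{lem:average}
The average of $\alpha$ is $\omega$.
\end{lem}

\begin{proof}
Since $g$ is odd, $\SL_g^\pm(\RR)$ preserves the orientation of $\Uni_g$. Let $\beta\in A_g$ have degree complementary to that of $\omega$. Then $\overline{\alpha}\wedge\beta=\int_{Y_{(g)}}h^*(\alpha'\wedge\beta)\,\td h$, and averaging a form of top degree does not change its integral. Hence
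\[
 \int_{\Uni_g/\Gamma_g}\overline{\alpha}\wedge\beta=\int_{\Uni_g/\Gamma_g}\alpha'\wedge\beta=\int_{\Uni_g/\Gamma_g}\omega\wedge\beta.
\]
The second equality is Stokes' theorem: $\beta$ is closed and extends to the compactification, where $\alpha'$ and $\omega$ define the same relative class. Now take $\beta$ to be the Hodge dual of $\overline{\alpha}-\omega$.
\end{proof}

Apply theorem~\ref{thm:main} to representatives of the classes $[\omega_c]$, where $\omega$ runs over a homogeneous basis of $V$. This proves theorem~\ref{thm:tensor} for $\HH_c$.

The classes $[\omega_c]$ are primitive \cite[Theorem 1.2]{BCGP}, and a free Lie algebra embeds in the tensor algebra on its generators. So $\Lie(\omega_c^5,\omega_c^9,\ldots)\otimes\RR$ embeds in the primitives of $\HH_c$. Each generator has degree twice its rank, so the image lies in $\bigoplus_gH_c^{2g}$. This is the embedding of theorem~\ref{thm:GL}.

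\subsection{The cohomology of \texorpdfstring{$\mathcal{A}_g$}{Ag}}
The bigraded Hopf algebra $\bigoplus_gW_0H_c^\bullet(\mathcal{A}_g;\RR)$ is constructed in \cite[Theorem 1.1 and \S1.3]{BCGP} as the graded dual of $\HH_c^\vee/(e)$, where $e$ is the generator in rank one. It is thus the Hopf subalgebra of $\HH_c$ which annihilates the ideal $(e)$. A primitive class of rank greater than one annihilates this ideal, so the subalgebra contains every $[\omega_c]$. The embeddings above therefore factor through it. This completes the proof of theorem~\ref{thm:tensor} and gives the embedding of theorem~\ref{thm:Ag}.

\subsection{Canonical generators of the motivic Lie algebra}
It remains to identify the free Lie algebra with $\gm\otimes\RR$ canonically. The Lie algebra $\gm$ is free on non-canonical generators $\sigma_3,\sigma_5,\ldots$, where $\sigma_{2k+1}$ has weight $2k+1$ \cite{DG}. Its pro-unipotent group has a canonical real point $\sv$, the single-valued period. The component of $\log\sv$ in weight $2k+1$ is congruent to $2\zeta(2k+1)\sigma_{2k+1}$ modulo commutators, in the usual normalisation \cite{Br14}. These components are therefore canonical free generators of $\gm\otimes\RR$, which already gives a canonical isomorphism.

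To obtain exactly the isomorphism of \cite{BPP}, define $\phi_{2k+1}\in\gm\otimes\RR$ of weight $2k+1$ by requiring that
\[
 \log\ \mathrm{Pexp}\int_0^1\sum_{k\geq1}u^{2k}(1-u)^{2k}\,\phi_{2k+1}\,\td u
 \qquad\text{and}\qquad-\log\sv
\]
agree in all odd weights, where $\mathrm{Pexp}$ is the path-ordered exponential. In weight $2k+1$, the left-hand expression is a positive multiple of $\phi_{2k+1}$ plus brackets of the preceding $\phi$'s. So the $\phi_{2k+1}$ exist, are unique, and are again free generators. We send $\phi_{2k+1}$ to $\omega_c^{4k+1}$. This completes the proofs of theorems \ref{thm:GL} and \ref{thm:Ag}.

The generators used in \cite{BPP} satisfy the same recursion \cite[\S4]{BPP}, so the two embeddings of $\gm\otimes\RR$ coincide. This comparison plays no part in the proofs above.

\end{document}
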